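# Optimal controls of polynomial systems can chatter on any nowhere dense closed set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct one polynomial single-input control system in which every closed nowhere dense set of times containing the endpoints is the exact set on which a unique optimal control has infinite variation. This is the converse of Sussmann's 1986 regularity theorem, and it answers Agrachev's questions on countable and null switching sets in the negative. We also construct one Carnot group in which every such set is, up to a $C^1$ change of time, the singular set of a unique length minimizer. In particular, sub-Riemannian geodesics can be non-smooth on a Cantor set of positive measure.

## 1. Introduction

Motta and Sartori [MS] extend the graph completion method to inputs whose variation may blow up at one instant. Their motivation is optimal control with endpoint constraints and no coercivity, where chattering is expected. Behind any such choice of inputs lies a basic question:

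*On how large a set of times can an optimal control be forced to have infinite variation?*

We answer this question for analytic systems.

### 1.1 Previous results

Consider
$$\dot q=f(q)+u\,g(q),\qquad |u|\le 1. \tag{1}$$
A *switching point* of a trajectory is a time at which it is not smooth.

- Fuller [F] found a polynomial system whose optimal switchings accumulate at one instant.
- Sussmann [S86] showed that smooth $f,g$ impose no regularity at all. For analytic $f,g$ he proved that, whenever one point can be steered to another, this can be done by a control that is analytic on an open dense set. He left open how much more is true.
- Boarotto and Sigalotti [BS] proved that for generic $f,g$ the switching set of a time-optimal trajectory is countable.

Agrachev [A14, Problem I.B] states the "main open question" for analytic systems as follows: *"Given two points connected by a time-optimal trajectory, can we connect them by a time-optimal trajectory with no more than a countable number of switching points?"* He adds that it is unknown whether a switching set of positive measure can be avoided.

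The same issue arises in sub-Riemannian geometry. Length minimizers of analytic structures are analytic on an open dense set [S14], and outside a finite set in dimension three [BFPR]. Non-smooth minimizers were found only recently [C+, RSS, CLN], each with one singular point. Examples with any finite number of singular points, in groups of growing rank, are announced in [CLN]. I know of no earlier example with infinitely many.

### 1.2 New results

Call $K\subset[0,1]$ *admissible* if it is closed, nowhere dense, and contains $0$ and $1$. Its *gaps* are the components of $[0,1]\setminus K$.

For integers $n,\delta$, consider the following system of the form (1):
$$\dot t=1,\qquad \dot w_j=w_{j+1}\ \ (0\le j<n-1),\qquad \dot w_{n-1}=u,\qquad \dot z_\alpha=(t,w_0,\dots,w_{n-1})^\alpha\ \ (|\alpha|\le\delta). \tag{2}$$

**Theorem A.** *There are $n,\delta$ such that for every admissible $K$ there are a point $q_K$ and a control $u_K:[0,1]\to[-1,1]$ with the following properties.*

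1. *The control $u_K$ steers (2) from $0$ to $q_K$. Up to null sets, no other integrable control does so, on any time interval.*
2. *It is real analytic on $[0,1]\setminus K$.*
3. *Every function equal to $u_K$ almost everywhere is discontinuous at each point of $K$, and has infinite variation on each neighbourhood of that point.*

Thus $u_K$ is the unique optimal control for minimum time, or for any other cost, and its switching set is exactly $K$. Taking a Cantor set of positive measure answers both of Agrachev's questions negatively. By Sussmann's theorem, nowhere density is necessary.

**Theorem B.** *There is a Carnot group $\mathbb G$ with the following property. For every admissible $K$ there are a $C^1$ diffeomorphism $h$ of $[0,1]$, as $C^1$-close to the identity as desired, and a constant-speed horizontal curve $\gamma:[0,1]\to\mathbb G$ such that:*

1. *$\gamma$ is the unique length minimizer between its endpoints;*
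2. *$\gamma$ is real analytic outside $h(K)$;*
3. *$\gamma$ is not $C^\infty$ in any neighbourhood of any point of $h(K)\cap(0,1)$.*

*In particular, the singular set of a minimizer can be a Cantor set of measure arbitrarily close to $1$.*

Theorem A also settles the question for the impulsive systems of [MS]. Recall that a *simple limit solution* [AR] is a pointwise limit of equibounded trajectories whose absolutely continuous inputs converge pointwise.

**Corollary C.** *Let $f,g$ be the fields of (2), and consider*
$$\dot q=f(q)+\xi g(q),\qquad \dot\xi=\dot u,\qquad (q,\xi,u)(0)=0,\qquad |u|\le1 .$$
*The cost $|q(1)-q_K|^2$ attains its minimum among simple limit solutions. Every minimizing input has infinite variation near every point of $K$.*

So even for polynomial data, minimizers need not exist among $BV_{loc}$ inputs, or among inputs whose variation blows up only on a null set.

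**Two conflicting statements in the literature.** A remark in [A14] says that Cantor switching sets can be avoided. Theorem A shows that this needs an extra hypothesis. The published result of this kind in [AS, Proposition 2] assumes that bang arcs are dense, whereas $u_K$ has no bang arcs. The preprint [P] asserts that minimizers of analytic sub-Riemannian structures have countable singular sets. Theorem B disproves that assertion.

**Scope.** I do not estimate the dimensions of the examples. The bang-bang version of Agrachev's question and the $C^1$ regularity of sub-Riemannian geodesics are not decided here.

### 1.3 Method and credit

We place an analytic bump on each gap. The bumps satisfy polynomial differential identities whose coefficients encode $K$, and these identities allow bumps only on gaps. Prescribing an integral then forces all the bumps to be present.

Concatenating bumps that solve an algebraic differential equation goes back to Rubel [R]. Storing data in the digits of a parameter is used by Bournez and Pouly [BP]. Forcing by finitely many integrals is analogous to finite forcibility of graphons [CKM]. Lemma 5 adapts the classical proof of the differential primitive element theorem [K].

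Section 4 builds on the squared constraint and peak estimate of [LS, C+, CLN]. Its use of many integrations was suggested by the announcement in [CLN] that primitives of the constraint improve calibration estimates.

## 2. Two tools

**Lemma 1.** *Let $L_1\ge1$, $L_{l+1}\ge2L_l$, and $c_l\in[-1,1]$. There is $\theta\in[0,4\pi]$ such that $|\cos(\theta L_l)-c_l|\le4\pi L_l/L_{l+1}$ for all $l\geq 1$.*

*Proof.* Choose $\alpha_l\in[0,2\pi)$ inductively so that $\cos\big(L_l\sum_{i\le l}\alpha_i/L_i\big)=c_l$. Put $\theta=\sum_i\alpha_i/L_i$, and bound the tail by a geometric series. ∎

Suppose a function $\Gamma\ge1$ is given on the gaps. Call a smooth function $\varphi$ on the gaps *tame* if
$$|\varphi^{(j)}|\le C_j\,\Gamma^{a(j+1)}\qquad(j\ge0),$$
where the $C_j$ are the same on all gaps and $a$ is an absolute constant.

Sums, products and derivatives of tame functions are tame. By Faà di Bruno's formula, so is $F\circ\varphi$ if $F$ and each of its derivatives are bounded on the range of $\varphi$.

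## 3. Proof of Theorem A

### 3.1 A differential equation that recognizes the gaps

Write each gap as $I=\{t:p_2-(t-p_1)^2>0\}$, with $p=p(I)\in[0,1]^2$. The set
$$\mathcal F=\{p(I): I\text{ a gap}\}\cup([0,1]\times\{0\})$$
is compact. For $\theta\in\mathbb R^3$ and $\tau\in\mathbb R$, put
$$E=e^{\tau^2},\qquad \zeta_0=e^{i\pi\tau},\qquad \zeta_j=e^{i\theta_j(E-1)}\quad(j=1,2,3), \tag{3}$$
$$H=C_0+(1+\tau^2)\Big[(p_1-\operatorname{Re}\zeta_1)^2+(p_2-\operatorname{Re}\zeta_2)^2-\operatorname{Re}\zeta_3+E^4(\operatorname{Im}\zeta_0)^2\Big]. \tag{4}$$

**Lemma 2.** *There is an absolute constant $C_0$ such that, for each $K$, some $\theta\in[0,4\pi]^3$ has the following properties. If $p\in\mathcal F$, then $H\ge1$ for all $\tau$. If $p\in[0,1]^2\setminus\mathcal F$, then $H=0$ for some $\tau$.*

*Proof.* Let $(y_l)$ be a dense sequence in $[0,1]^2$. Apply Lemma 1 three times with $L_l=e^{l^2}-1$, so that at $\tau=l$
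$$\operatorname{Re}(\zeta_1,\zeta_2,\zeta_3)=\big(y_l,\ \min\{1,\operatorname{dist}(y_l,\mathcal F)^2\}\big)+O(e^{-2l}). \tag{5}$$

Let $p\in\mathcal F$. It suffices to bound the bracket in (4) below by $-C/(1+\tau^2)$. This is clear if $|\tau|\le2$ or $E^4\sin^2\pi\tau\ge1$. Otherwise $|\tau|$ is within $E^{-2}$ of a positive integer $l$, and $|E-e^{l^2}|\le C|\tau|/E$. So (5) holds at $\tau$ with error $O(\tau^{-2})$. The bound follows because $|p-y_l|\ge\operatorname{dist}(y_l,\mathcal F)$.

If $p\notin\mathcal F$, choose a subsequence $y_l\to p$. Along it, $H\to-\infty$ at $\tau=l$. Since $H>0$ at $\tau=1/2$, it has a zero. ∎

Now treat
$$x=(p_1,p_2,E,r,\zeta_0,\dots,\zeta_4)\in\mathbb R^4\times\mathbb C^5=\mathbb R^d,\qquad d=14,$$
as independent variables. Set
$$\rho=p_2-(t-p_1)^2,\qquad \tau=(t-p_1)/\rho,\qquad \omega=(E/\rho)^k,$$
where $k\ge2$ is an absolute integer fixed in Lemma 4. Formula (4) now defines $H$ as a function of $(t,x)$.

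Let $\dot x=V(c,t,x)$ be the following system, with parameters $c=(\theta_1,\theta_2,\theta_3,n)$:
$$\begin{gathered}
\dot p=0,\qquad \dot E=2\tau\tau_tE,\qquad \dot r=-(n+3)k\,(2\tau\tau_t-\rho_t/\rho)\,r,\\
\dot\zeta_0=i\pi\tau_t\zeta_0,\qquad \dot\zeta_j=2i\theta_j\tau\tau_tE\,\zeta_j\ \ (j=1,2,3),\qquad \dot\zeta_4=i\omega\zeta_4 .
\end{gathered} \tag{6}$$
Subscripts $t$ denote partial derivatives. The system is triangular, and each equation is linear in its own unknown. Hence every maximal solution is analytic and is defined on a whole component of $\{t:\rho\ne0\}$.

On a gap, $\tau$ runs through all of $\mathbb R$. Each gap $I$ carries the solution $x^I$ given by $p=p(I)$, by (3), and by
$$r=\omega^{-n-3},\qquad \zeta_4=\exp\Big(i\int_{p_1}^t\omega\Big).$$

Let $\lambda_0(t),\dots,\lambda_d(t)$ be polynomials of degree at most $d$, to be chosen later. With $x_0=1$, define
$$W=r\Big(\omega^3\operatorname{Re}\zeta_4+\Psi+\sum_{i=0}^d\lambda_ix_i\Big),\qquad
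\Psi=\frac1{H^2}+\frac{(E-1)^2+\sum_{j=0}^4|\zeta_j-1|^2}{(t-p_1)^2}.$$
The function $\Theta=\rho^3r(t-p_1)H$ is a polynomial in $(t,x)$. Both $V$ and $W$ are polynomials divided by powers of $\Theta$.

In the next two lemmas, $n$ is any positive integer and $\theta$ is given by Lemma 2.

**Lemma 3.** *Let $x$ be a maximal solution of (6) with domain $I\subset(0,1)$. Suppose that along $x$ we have $\Theta\not\equiv0$ and $r\omega^{n+3}\equiv1$, and that the meromorphic function $W$ has no pole in $I$. Then $I$ is a gap and $x=x^I$.*

*Proof.* Since $I$ is bounded, $I=\{\rho>0\}$. So $p\in[0,1]^2$ and $p_2>0$.

As $r$ never vanishes, $\Psi$ has no pole. Neither do its two nonnegative summands. The second summand gives $E=\zeta_0=\dots=\zeta_4=1$ at $t=p_1$, so (3) and the formula for $\zeta_4$ hold. The first shows that $H$ has no zero. By Lemma 2, $p\in\mathcal F$. ∎

Define $\bar w=W(t,x^I(t))$ on each gap $I$, and $\bar w=0$ elsewhere on $\mathbb R$.

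**Lemma 4.** *For a sufficiently large absolute constant $k$, the function $\bar w$ is analytic on the gaps and $n$ times differentiable everywhere. Its derivatives of order at most $n$ are bounded and vanish on $K$. At either end of each gap, $\bar w^{(n)}$ has upper limit $1$ and lower limit $-1$ from inside the gap.*

*Proof.* Take $\Gamma=E/\rho$. On each gap it increases with $|t-p_1|$. The functions $E$, $\zeta_0,\dots,\zeta_3$ and $\Gamma'/\Gamma$ are tame. So is $H^{-2}$, because $H\ge1$. None of these functions depends on $k$ or $n$.

Write $\varphi\in\mathcal S^\mu$ if $|\varphi^{(j)}|\le C_j\omega^{\mu+j}$ for all $j$, uniformly over the gaps. Orders add under multiplication. Fix $k$ so large that the tame functions just listed, and their first derivatives, lie in $\mathcal S^{1/2}$. The equations for $\omega^\mu$ and $\zeta_4$ then give, by induction on the number of derivatives,
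$$\omega^\mu\in\mathcal S^\mu,\qquad(\omega^\mu)'\in\mathcal S^{\mu+1/2},\qquad\zeta_4\in\mathcal S^0 .$$

For $\varphi\in\{E,\zeta_0,\dots,\zeta_4\}$, the monotonicity of $\Gamma$ gives
$$\frac{\varphi(t)-1}{t-p_1}=\int_0^1\varphi'\big(p_1+s(t-p_1)\big)\,ds\in\mathcal S^1 .$$
Thus $\Psi$ is analytic and lies in $\mathcal S^2$, and $\bar w-\omega^{-n}\operatorname{Re}\zeta_4\in\mathcal S^{-n-1}$. Differentiating repeatedly,
$$\bar w^{(j)}-\omega^{j-n}\operatorname{Re}(i^j\zeta_4)\in\mathcal S^{j-n-1/2}.$$

For $j<n$ we obtain $|\bar w^{(j)}|\le C/\omega\le C\operatorname{dist}(t,K)^2$, which proves the assertions at points of $K$. For $j=n$ we obtain $\bar w^{(n)}=\operatorname{Re}(i^n\zeta_4)+O(\omega^{-1/2})$. Both $\omega$ and its integral diverge at each end of a gap, which gives the stated limits. ∎

### 3.2 Recovering $x$ from the scalar function $W$

In this subsection **all four entries of $c$, including $n$, are real variables**. The bounds obtained will therefore not depend on $n$ or $K$.

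Introduce variables $\lambda=(\lambda_i^j)_{0\le i,j\le d}\in\Lambda=\mathbb R^{(d+1)^2}$ for the derivatives $\lambda_i^{(j)}$. Put
$$D=\partial_t+V\cdot\partial_x+\sum_{i}\sum_{j<d}\lambda_i^{j+1}\partial_{\lambda_i^j},\qquad W_j=D^jW .$$
For $j\le d$, the function $W_j$ involves only those $\lambda_i^l$ with $l\le j$, and
$$\partial W_j/\partial\lambda_i^j=rx_i. \tag{7}$$
For a polynomial $F(c,t,\lambda,w_0,\dots,w_d)$, let $F^*$ be the result of substituting $w_j=W_j$. Let $\mathcal X=\{(c,t,x):\Theta\ne0\}$.

**Lemma 5.** *There are relatively Zariski closed sets $\mathcal X=X_1\supsetneq\dots\supsetneq X_{N+1}=\emptyset$, polynomials $Q_\nu$, and $\mathbb R^d$-valued polynomials $A_\nu$, such that*
$$A_\nu^*=x\,Q_\nu^*\ \text{ on }X_\nu\times\Lambda,\qquad X_{\nu+1}=\{y\in X_\nu:Q^*_\nu(y,\cdot)\equiv0\}.$$

*Proof.* Let $X=X_\nu$ be nonempty, and let $B$ be its projection to the $(c,t)$ variables. Call $F$ a *relation* if $F^*=0$ on $X\times\Lambda$. Call it *trivial* if it vanishes on $B\times\Lambda\times\mathbb R^{d+1}$.

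The image of $X\times\Lambda$ under $(c,t,\lambda,W_0,\dots,W_d)$ is semialgebraic, of dimension at most $\dim B+d+\dim\Lambda$. Its Zariski closure has the same dimension, so it cannot contain $B\times\Lambda\times\mathbb R^{d+1}$. Hence a nontrivial relation exists. Any such relation involves some $w_j$.

Choose a nontrivial relation $F$ whose highest variable $w_l$ has the least possible index and, subject to this, the least degree in $w_l$. The derivative $F_{w_l}$ is nontrivial, since otherwise $F|_{w_l=0}$ would be a smaller nontrivial relation. By minimality, $F_{w_l}$ is not a relation.

Differentiate $F^*=0$ with respect to $\lambda_i^l$. By (7),
$$(F_{\lambda_i^l})^*=-rx_i\,(F_{w_l})^*\quad\text{on }X\times\Lambda .$$
Take $Q_\nu=F_{\lambda_0^l}$ and $A_\nu=(F_{\lambda_i^l})_{1\le i\le d}$. Since $r\ne0$ on $\mathcal X$, the set $X_{\nu+1}$ is a proper closed subset of $X_\nu$. The process stops by Noetherianity. ∎

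Define the polynomials
$$S_\nu=w_0\,Q_\nu^{1+\deg\Theta}\,\Theta(t,A_\nu/Q_\nu).$$
Each is divisible by $w_0Q_\nu$.

**Lemma 6.** *There is an absolute integer $m$ with the following property. For any $c$, any $\lambda_i(t)$, and any solution of (6) with $\Theta\not\equiv0$, each $S_\nu^*$ either vanishes identically along the solution or has only zeros of order at most $m$.*

*Proof.* Write $S_\nu^*=Z/\Theta^a$ with $Z$ a polynomial. The operator $D$ is a derivation of the Noetherian ring $\mathbb R[c,t,x,\lambda,1/\rho]$. So for some $m$ the ideal $(Z,DZ,\dots,D^mZ)$ contains every $D^jZ$.

A zero of $Z$ of order greater than $m$ along a solution is therefore a zero of infinite order. Dividing by the analytic function $\Theta^a$ cannot raise the order of a zero. Take the largest $m$ over all $\nu$. ∎

### 3.3 Finitely many integrals determine $\bar w$

Now fix $n=d+m+2$. For a polynomial $F(c,t,\lambda,w_0,\dots,w_{n-1})$ and a function $w\in C^{n-1}$, write $F[w]$ for the result of substituting the derivatives of $w$ and of the $\lambda_i$.

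We define two nonnegative polynomials for each $\nu$. The first is
$$G_\nu=\sum_{j=0}^m\Big(\frac{d^j}{dt^j}S_\nu\Big)^2,$$
with total derivatives. Since $w_0$ divides $S_\nu$, it vanishes when $w_0=\dots=w_{n-1}=0$.

For the second, put $\xi=A_\nu/Q_\nu$ and consider the equations
$$\frac{d\xi}{dt}=V(c,t,\xi),\qquad w_0=W(t,\xi),\qquad (r\omega^{n+3})(t,\xi)=1. \tag{8}$$
Multiply the difference of the two sides of each scalar equation by a power of $S_\nu$, so that it becomes a polynomial divisible by $S_\nu$. Let $P_\nu$ be the sum of the squares of these polynomials. Then $P_\nu=0$ where $S_\nu=0$. Elsewhere, $P_\nu=0$ is equivalent to (8).

Let $\delta$ bound the degrees of all the $P_\nu$ and $G_\nu$. **Neither $n$ nor $\delta$ depends on $K$.**

Fix $K$ and its $\theta$. The *level* of a gap $I$ is the largest $\nu$ such that $(c,t,x^I(t))\in X_\nu$ for all $t\in I\setminus\{p_1\}$. For this $\nu$, choose $t_I\in I$ at which that point lies in $X_\nu\setminus X_{\nu+1}$.

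At this point, $Q_\nu^*$ and $W$ are nonzero polynomials in $\lambda$. There are only countably many gaps, and $x^I$ does not depend on $\lambda$. So we can choose the coefficients of the $\lambda_i(t)$ outside a null set, in such a way that
$$S_\nu[\bar w](t_I)\ne0\quad\text{for every $\nu$ and every gap $I$ of level }\nu. \tag{9}$$
By Lemma 5, and because $\bar w=0$ on $K$,
$$P_\nu[\bar w]=0\quad\text{on $K$ and on all gaps of level at least }\nu. \tag{10}$$

**Proposition 7.** *Let $w\in C^{n-1}[0,1]$ have vanishing derivatives of orders $0,\dots,n-1$ at both endpoints. If*
$$\int_0^1P_\nu[w]=\int_0^1P_\nu[\bar w],\qquad\int_0^1G_\nu[w]=\int_0^1G_\nu[\bar w]\qquad(1\le\nu\le N),$$
*then $w=\bar w$.*

*Proof.* Assume inductively that $w=\bar w$ on the union $U$ of the gaps of level less than $\nu$. We drop the index $\nu$ from the polynomials. Put $O=[0,1]\setminus U$. By (10),
$$\int_OP[w]=0,\qquad\int_OG[w]=\int_OG[\bar w]. \tag{11}$$

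The boundary of $O$ lies in $\{0,1\}\cup(\overline U\cap K)$, where the $(n-1)$-jet of $w$ vanishes. Hence
$$O_+=\{t\in O:G[w](t)>0\}$$
is an open subset of $(0,1)$. On $O_+$ we have $P[w]=0$, and the zeros of $S[w]$ are isolated. Away from these zeros, $\xi=A[w]/Q[w]$ satisfies (8).

*Claim. Every $t_0\in O_+$ with $S[w](t_0)\ne0$ lies in a gap on which $w=\bar w$.*

Let $x$ be the maximal solution of (6) that agrees with $\xi$ near $t_0$, and let $I$ be its domain. The function $\hat w=W(t,x(t))$ is meromorphic on $I$ and equals $w$ near $t_0$. By analytic continuation,
$$A[\hat w]=x\,Q[\hat w],\qquad r\omega^{n+3}=1,\qquad S[\hat w]\not\equiv0\qquad\text{on }I .$$

Let $J$ be the largest open interval with $t_0\in J\subset I\cap O_+$ on which $w=\hat w$. Suppose that an endpoint $t_1$ of $J$ belongs to $I$. Then $\hat w$ is bounded on one side of $t_1$, so it has no pole there. Moreover, $w$ and $\hat w$ have the same $(n-1)$-jet at $t_1$.

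By Lemma 6, $S[\hat w]$ vanishes at $t_1$ to order at most $m$. So $G[w](t_1)>0$, and $t_1\in O_+$ because $O$ is closed.

The factor $Q[\hat w]$ also vanishes to order at most $m$. The functions $A[w]$ and $Q[w]$ have the same Taylor polynomials of degree $m$ at $t_1$ as $A[\hat w]$ and $Q[\hat w]$. Therefore $\xi(t)\to x(t_1)$ as $t\to t_1$ **from both sides**.

Now $\xi$ solves (6) on a punctured neighbourhood of $t_1$, and (6) is regular at $(t_1,x(t_1))$. Uniqueness gives $\xi=x$ there. By (8), $w=\hat w$ near $t_1$, contradicting the maximality of $J$.

Thus $I=J\subset(0,1)$, and $\hat w$ has no pole. Lemma 3 proves the claim.

Let $\mathcal J$ be the family of gaps in $O$ on which $w=\bar w$. By the claim, these gaps cover $O_+$ up to a countable set. So (11) gives
$$\sum_{I\in\mathcal J}\int_IG[\bar w]=\int_OG[w]=\sum_{\text{gaps }I\subset O}\int_IG[\bar w].$$
By (9), each gap of level $\nu$ contributes a positive term on the right. It must therefore belong to $\mathcal J$.

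This completes the induction. The gaps are dense, so $w=\bar w$ everywhere. ∎

**Proof of Theorem A.** Choose $\kappa>0$ so that $u_K=\kappa\bar w^{(n)}$ satisfies $|u_K|\le1$. Let $q_K$ be the endpoint of its trajectory from $0$.

Any other trajectory from $0$ to $q_K$ takes time $1$. For it, $w=w_0/\kappa$ has the same endpoint jets as $\bar w$, and the same integrals of all monomials of degree at most $\delta$. Proposition 7 gives $w=\bar w$, which proves (1).

Lemma 4 gives (2). It also gives (3), because gap endpoints are dense in $K$ and the oscillations occur inside the gaps, where $u_K$ is continuous. ∎

**Proof of Corollary C.** For absolutely continuous inputs, $\xi=u$. By dominated convergence in the triangular system (2), the $q$-component of a simple limit solution is the ordinary trajectory of its input.

The inputs $u_j(t)=j\int_{t-1/j}^tu_K$, with $u_K=0$ for negative times, are Lipschitz, bounded by $1$, and zero at $0$. They converge everywhere to $u_K$, since $u_K$ is everywhere the derivative of a Lipschitz function. So the minimum is $0$ and is attained. By Theorem A, every minimizing input equals $u_K$ almost everywhere. ∎

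All these trajectories stay in a fixed compact set. Cutting off the fields outside it gives the growth hypothesis of [MS].

## 4. From stable identities to shortest curves

The notation of Section 3 is no longer in use.

We use the standard description of the free Carnot group of a given step over $\mathbb R^{1+d}$ [FV, Chapter 7]. Horizontal curves from the identity are lifts of curves in $\mathbb R^{1+d}$ from $0$, and lifting preserves length. Two lifts have the same endpoint exactly when the iterated integrals of the two curves agree up to that step. Products of iterated integrals are linear combinations of iterated integrals, with orders adding.

**Proposition 8.** *Let $k\ge2$, and let $\bar Y\in C^{2k+2}(\mathbb R,\mathbb R^d)$ be supported in $[0,1]$. Let $P$ be a nonconstant polynomial map with $P(t,\bar Y,\bar Y')=0$ on $\mathbb R$. Put $\beta=\sum_{j\le2k+2}|\bar Y^{(j)}|$. Assume that the following holds for some $\alpha>1/(k-1)$.*

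> **(S)** *For every $B$ there is $C$ such that, if $Y\in C^1(\mathbb R,\mathbb R^d)$ is supported in $[-B,B]$ and*
> $$|Y|,|Y'|\le B,\qquad\int Y=\int\bar Y,\qquad|P(t,Y,Y')|\le\varepsilon,$$
> *then $\beta\,|Y-\bar Y|\le C\varepsilon^\alpha$ everywhere.*

*Then for all small $\kappa>0$, the curve $\bar\gamma(t)=(t,\kappa\bar Y^{(k)}(t))$, $0\le t\le1$, lifts to the unique length minimizer between its endpoints in the free Carnot group of step $2(k+1)\deg P+1$.*

*Proof.* All constants below are independent of $\kappa$ and of the competitor.

Let $\gamma(s)=(t(s),\kappa y_k(s))$, $0\le s\le L$, be a unit-speed curve from $0$ with the same iterated integrals as $\bar\gamma$. Suppose $L\le\bar L$, where $\bar L\le1+C\kappa^2$ is the length of $\bar\gamma$. Write $dt=\dot t\,ds$, and define $y_j(s)=\int_0^sy_{j+1}\,dt$ for $j<k$. Put $F=P(t,y_0,y_1)$. Equality of the iterated integrals gives
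$$t(L)=1,\qquad y_j(L)=0,\qquad\int y_0\,dt=\int\bar Y,\qquad\int|F|^2\,dt=0. \tag{12}$$
Extend to all $s\in\mathbb R$ by $\dot t=1$ and $y_j=0$ outside $[0,L]$. There $F=0$.

Since
$$\int|\dot\gamma-(1,0)|^2ds=2(L-1)\le C\kappa^2,$$
all the $y_j$ are bounded by a constant.

*Step 1: the excess.* Let $(T(t),N(t))$ be the unit vector in the direction $(1,\kappa\bar Y^{(k+1)}(t))$. For small $\kappa$ we have $T\ge3/4$ and $|N^{(k+1)}|\le C\beta$. Define
$$\Delta=\tfrac12\int\big|\dot\gamma-(T,N)(t(s))\big|^2ds\le C\kappa^2 .$$
If $\Delta=0$, then $\gamma$ is the arclength parametrization of $\bar\gamma$. So suppose $\Delta>0$. Expanding the square gives
$$\Delta=L-\bar L-\kappa\int N(t)\cdot d\big(y_k-\bar Y^{(k)}(t)\big).$$
Integrate by parts $k+1$ times. The boundary terms vanish by (12), and we obtain
$$\Delta\le C\sup_s\,\beta(t(s))\,\big|y_0(s)-\bar Y(t(s))\big|. \tag{13}$$

The set $Z=\{s:\dot t<1/2\}$ has measure at most $32\Delta$. Consequently
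$$t(s_2)-t(s_1)\ge\tfrac12(s_2-s_1)-C\Delta\qquad(s_1<s_2). \tag{14}$$

We will use Taylor's formula along $\gamma$. If $dF_j=F_{j+1}\,dt$ for $j<l$ and $F_l$ is bounded, then repeated integration gives
$$F_0(s)=\sum_{j<l}F_j(s_0)\frac{(t(s)-t(s_0))^j}{j!}+O(|s-s_0|^l). \tag{15}$$
This does not require $t(s)$ to be monotone. It applies to $y_0$ with $l=k$, and to $y_1$ and $F$ with $l=k-1$.

*Step 2: the constraint is almost satisfied.* Let $M=\max|F|=|F(s_0)|$, with $s_0\in[0,L]$. The last identity in (12) gives $\frac12\int_{Z^c}|F|^2ds\le M^2|Z|$. Hence
$$\int|F|^2ds\le CM^2\Delta .$$

Let $p$ be the Taylor polynomial of $F$ in (15), so $|p(t(s_0))|=M$. Let $R$ be a large constant, and take $\kappa$ small enough that $R\Delta\le1$. By (14), as $s$ runs over $[s_0,s_0+R\Delta]$, the values $t(s)$ cover $[t(s_0),t(s_0)+R\Delta/4]$. Using $|\dot t|\le1$ and the equivalence of norms on polynomials of bounded degree,
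$$C^{-1}M^2R\Delta\le\int_{s_0}^{s_0+R\Delta}|p(t(s))|^2ds\le CM^2\Delta+C(R\Delta)^{2k-1}.$$
Here $C$ does not depend on $R$. Fix $R$ large enough to absorb the first term on the right. Then
$$M\le C\Delta^{k-1}. \tag{16}$$

*Step 3: replacing the competitor by a graph.* Choose $\phi\in C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,k$. Define
$$Y(\tau)=\int_{\mathbb R}\frac1\Delta\,\phi\Big(\frac{\tau-t(s)}\Delta\Big)\,y_0(s)\,\dot t(s)\,ds .$$
Integration by parts shows that $Y'$ is given by the same formula with $y_1$ in place of $y_0$. Also $\int Y=\int\bar Y$, by (12).

For $\tau=t(s_0)$, with $s_0$ now arbitrary, (14) confines the integrand to $|s-s_0|\le C\Delta$. Insert (15) and use the moment conditions. This gives
$$Y(t(s_0))=y_0(s_0)+O(\Delta^k),\qquad Y'(t(s_0))=y_1(s_0)+O(\Delta^{k-1}).$$

Together with (16), this shows that $Y$ satisfies the hypotheses of (S), with a fixed $B$ and $\varepsilon=C\Delta^{k-1}$. Then (13) yields
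$$\Delta\le C\Delta^{\alpha(k-1)}+C\Delta^k .$$
Both exponents exceed $1$. For small $\kappa$ this contradicts $0<\Delta\le C\kappa^2$. ∎

## 5. Proof of Theorem B

We construct functions $\bar Y$ of arbitrarily high finite smoothness that satisfy (S) with an exponent **independent of that smoothness**.

### 5.1 Exponential equations for the gaps

We may assume that all gap endpoints are rational. To see this, enumerate those in $(0,1)$ as $e_1,e_2,\dots$, and take $h_1=\mathrm{id}+\sum_j\varphi_j$. Here $\varphi_j$ is smooth, vanishes at $0,1,e_1,\dots,e_{j-1}$, and is chosen to make $h_1(e_j)$ rational. The sum of the $C^1$ norms can be as small as we wish. Replace $K$ by $h_1(K)$.

Give the gaps distinct integer labels $n\ge1$, so that the endpoints $\bar a_1(n)<\bar a_2(n)$ of the gap labelled $n$ lie in $n^{-1}\mathbb Z$. If $n$ is not a label, put $\bar a_1(n)=\bar a_2(n)=0$. Lemma 1 gives $\theta_1,\theta_2\in[0,4\pi]$ with
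$$\big|\cos(\theta_je^{2n^2})-\bar a_j(n)\big|\le\frac1{10n}\qquad(n\ge1,\ j=1,2). \tag{17}$$

Consider the following eight equations, in real unknowns $a_1,a_2,n,L,x_1,x_2$ and complex unknowns $z_1,z_2$:
$$\begin{gathered}
e^{x_1}=n,\qquad e^{2\pi in}=1,\qquad e^{2n^2}=L,\\
e^{2\pi ina_j}=1,\qquad e^{i\theta_jL}=z_j\qquad(j=1,2),\\
e^{x_2}=1-4n^2\sum_{j=1}^2(a_j-\operatorname{Re}z_j)^2 .
\end{gathered} \tag{18}$$
Write them as $e^{\mu_j}=\nu_j$ for $1\le j\le8$, where $\mu_j$ and $\nu_j$ are polynomials in the unknowns. Add unknowns $\tilde\nu_j$ with $\nu_j\tilde\nu_j=1$, and let $c$ be the vector of all the unknowns.

Each gap $I$ determines a solution $c^I$, in which $n$ is its label and $a_1<a_2$ are its endpoints. Indeed, by (17), the last right-hand side in (18) then lies in $[0.92,1]$.

### 5.2 The function $\bar Y$ and its identities

Let $b$ be a large odd integer, and put $\rho=(t-a_1)(a_2-t)$. Consider the following relations for
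$$v=(c,\sigma,\zeta_1,\dots,\zeta_8,f_1,\dots,f_8,r_1,\dots,r_b),$$
where $\zeta_j$ and $f_j$ are complex:
$$\begin{gathered}
c'=0,\qquad\nu_j\tilde\nu_j=1,\qquad(a_2-a_1)\sigma=2t-a_1-a_2,\\
(a_2-a_1)\zeta_j'=4\mu_j\zeta_j,\qquad\zeta_j=1+2\sigma(\nu_j-1)+\sigma(2\sigma-1)f_j,\\
Lr_1=\rho,\qquad r_{i+1}=r_1r_i\quad(1\le i<b).
\end{gathered} \tag{19}$$

On a gap $I$ they have an analytic solution $v^I$, with $c=c^I$ and $\zeta_j=e^{2\mu_j\sigma}$. The function $f_j$ is regular at $\sigma=0$ and $\sigma=1/2$ because $e^{\mu_j}=\nu_j$. In fact, it is half the second divided difference of $e^{2\mu_j\sigma}$ at the points $0,1/2,\sigma$.

Regard $v$ as a real vector. Define
$$\bar Y=(\rho/L)^b\,(1,v^I)\quad\text{on each gap }I,\qquad\bar Y=0\quad\text{elsewhere}.$$
Its first component is $\bar Y_0=(\rho/L)^b\ge0$.

Put $\Gamma=L/\rho$. We have $|\mu_j|\le CL$, $e^{|\operatorname{Re}\mu_j|}\le L$, and $(a_2-a_1)^{-1}\le n\le L$. So the components of $v^I$ are tame, with exponent independent of $b$. It follows that
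$$|\bar Y^{(j)}|\le C_{j,b}\,\Gamma^{-b+a_0(j+1)} \tag{20}$$
for an absolute constant $a_0\ge1$.

For a general vector $Y=(Y_0,\hat Y)$, substitute $v=\hat Y/Y_0$ in (19), and add the relation $Y_0=r_b$. These relations have degree bounded independently of $b$. So for an absolute integer $D$, multiplication by $Y_0^D$ turns them into polynomials in $(t,Y,Y')$ that are divisible by $Y_0$. Let $P$ be the vector of these polynomials. Then $P(t,\bar Y,\bar Y')=0$ on $\mathbb R$.

### 5.3 Stability

**Lemma 9.** *There is an absolute constant $\alpha>0$ such that, for every sufficiently large $b$, the hypotheses of (S) imply*
$$\bar Y_0^{1/2}\,|Y-\bar Y|\le C\varepsilon^\alpha .$$
*The constant $C$ may depend on $b$, $B$ and $K$.*

*Proof.* We may assume that $\varepsilon>0$ is small. Write $\varepsilon=\eta^{A+D}$, where $A$ is a large absolute constant.

We write $X\approx X'$ if $|X-X'|\le C\eta^{A-a}$, where $a$ is an absolute constant independent of $A$ and $b$. Only finitely many such exponents occur below, and we take $A>2a+4$ for all of them.

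The main assertion is
$$Y_0(t)>2^b\eta\quad\Longrightarrow\quad|Y(t)-\bar Y(t)|\le\eta. \tag{21}$$
To prove it, let $J$ be a component of $\{Y_0>\eta\}$ on which $Y_0$ somewhere exceeds $2^b\eta$. On $\overline J$, the vector $v=\hat Y/Y_0$ satisfies
$$|v|\le C/\eta,\qquad|v'|\le C/\eta^2 .$$
The relations (19) and $Y_0=r_b$ hold there with error at most $\eta^A$.

*Step 1: the shape of $Y_0$.* Let $c^*$ be the value of $c$ at one point of $J$, so $c\approx c^*$ on $J$. Stars denote quantities computed from $c^*$ and $t$. The relations $\nu_j\tilde\nu_j\approx1$ give $|\nu_j^*|\ge\eta/C$. In particular, $|L^*|\ge\eta/C$.

The relations for the $r_i$ give $|Y_0-r_1^b|\le C\eta^A\max(1,|r_1|)^b$. Since $Y_0$ is bounded, so is $r_1$. Therefore, with no loss of exponent depending on $b$,
$$r_i\approx(\rho^*/L^*)^i,\qquad Y_0\approx(\rho^*/L^*)^b. \tag{22}$$

At both ends of $J$ we have $Y_0=\eta$. Hence $\rho^*$ has no zero on $\overline J$, and $|\rho^*|$ has an interior maximum. Since $\rho^*$ is strictly concave, it is positive on $J$, and $J$ contains the midpoint of its roots.

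By (22), $\rho^*\ge\eta^2/C$ on $J$. So $|a_2^*-a_1^*|\ge\eta/C$, and
$$\sigma\approx\sigma^*:=\frac{2t-a_1^*-a_2^*}{a_2^*-a_1^*}\in(-1,1).$$
The function $\rho^*$ is proportional to $1-(\sigma^*)^2$, and $2^b(3/4)^b>1$. So by (22), $J$ contains all times with $|\sigma^*|\le1/2$.

*Step 2: the exponential equations.* Regard $\zeta_j$ as a function of $\sigma^*$. Then (19) gives
$$\frac{d\zeta_j}{d\sigma^*}\approx2\mu_j^*\zeta_j,\qquad\zeta_j(0)\approx1,\qquad\zeta_j(1/2)\approx\nu_j^*.$$
If $\operatorname{Re}\mu_j^*\le0$, variation of constants from $0$ to $1/2$ gives $e^{\mu_j^*}\approx\nu_j^*$. Otherwise, the same formula from $1/2$ to $0$ gives $\nu_j^*e^{-\mu_j^*}\approx1$. Since $|\nu_j^*|^{\pm1}\le C\eta^{-a}$, in both cases
$$e^{\mu_j^*}\approx\nu_j^*,\qquad e^{|\operatorname{Re}\mu_j^*|}\le C\eta^{-a}.$$
A second use of variation of constants now gives $\zeta_j\approx e^{2\mu_j^*\sigma^*}$ throughout $J$.

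*Step 3: identifying the gap.* We read the equations (18) in order. The first, with $|n^*|\ge\eta/C$, shows that $n^*\ge\eta/C$. The second then gives $n^*\approx n$ for an integer $n\ge1$. The next five give
$$L^*\approx e^{2n^2},\qquad a_j^*\approx\hat a_j\in n^{-1}\mathbb Z,\qquad z_j^*\approx\exp(i\theta_je^{2n^2}).$$

The last equation, with $|\nu_8^*|\ge\eta/C$, shows that its right-hand side is positive. So $|a_j^*-\operatorname{Re}z_j^*|<1/(2n^*)$. By (17), and since $n\le C/\eta$, we get $|\hat a_j-\bar a_j(n)|<1/n$. Both numbers lie in $n^{-1}\mathbb Z$, so they are equal.

Since $|a_2^*-a_1^*|\ge\eta/C$, the integer $n$ is the label of a gap $I$. Taking logarithms and reciprocals for the remaining unknowns gives $c^*\approx c^I$.

By (22), $J\subset I$, and $\Gamma\le C/\eta$ on $J$. Moreover $Y_0\approx\bar Y_0$, and all components of $v$ except possibly the $f_j$ are $\approx$ those of $v^I$.

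For the $f_j$, (19) gives
$$\sigma^I(2\sigma^I-1)(f_j-f_j^I)\approx0 .$$
Thus $|f_j-f_j^I|\le C\eta^{A/2-a}$ at distance at least $\eta^{A/2}$ from the two zeros of the prefactor. The bound $|(f_j-f_j^I)'|\le C\eta^{-a}$ extends this estimate to all of $J$. This proves (21).

*Step 4: no large bump is missing.* By (21), $Y_0\le\bar Y_0+C\eta$ everywhere. The two functions have equal integrals and bounded supports, so $\|Y_0-\bar Y_0\|_{L^1}\le C\eta$. They are uniformly Lipschitz, so $\|Y_0-\bar Y_0\|_\infty\le C\eta^{1/2}$.

At each time, therefore, either (21) applies or $\bar Y_0\le C\eta^{1/2}$. In both cases $\bar Y_0^{1/2}|Y-\bar Y|\le C\eta^{1/4}$. Take $\alpha=1/(4(A+D))$. ∎

### 5.4 Conclusion

Fix an integer $k>1+1/\alpha$, and then a sufficiently large odd $b\ge2a_0(2k+3)$. By (20),
$$|\bar Y^{(j)}|\le C\,\bar Y_0^{1/2}\le C\operatorname{dist}(t,K)^2\qquad(j\le2k+2).$$
Hence $\bar Y\in C^{2k+2}(\mathbb R)$ and $\beta\le C\bar Y_0^{1/2}$. Lemma 9 now gives (S).

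By Proposition 8, for small $\kappa$ the curve $(t,\kappa\bar Y^{(k)}(t))$ lifts to a unique minimizer. The number of components of $Y$, the integer $k$, and a bound for $\deg P$ are independent of $K$. Raising the step only removes competitors, so one free Carnot group serves for all $K$.

The lift is analytic on the gaps. At a gap endpoint in $(0,1)$, the nonnegative function $\bar Y_0$ vanishes from inside the gap to exactly the odd order $b$. It therefore cannot be $C^b$ near that endpoint. Such endpoints are dense in $K\cap(0,1)$, so $\bar Y^{(k)}$ is not smooth near any point of this set.

Finally, normalized arclength $h_2(t)$ is a $C^1$ diffeomorphism of $[0,1]$. It is analytic on the gaps and tends to the identity in $C^1$ as $\kappa\to0$. If the constant-speed curve were smooth near $h_2(t_0)$, its first horizontal coordinate would have a smooth local inverse. Then $\bar Y^{(k)}$ would be smooth near $t_0$. Theorem B follows with $h=h_2\circ h_1$. ∎
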